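\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{zam}{Remark}
\newtheorem{pred}{Proposition}
\newcommand{\dvo}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F_2}

\title{On the Chisini problem over an arbitrary surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a generic morphism of degree $\geq 5$ onto an arbitrary smooth projective surface, not factoring through a non-trivial unramified covering. We prove that $f$ is determined by its discriminant curve if this curve moves in an equisingular family of dimension at least two. One dimension is enough if the normal bundle of the normalized curve has positive degree. This gives Chisini's conjecture for the plane, together with its analogues for all toric and abelian surfaces and for homogeneous varieties of any dimension, provided the discriminant is singular. The bounds $5$ and two are sharp. For rigid curves uniqueness can fail in arbitrarily large degrees.
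\end{abstract}

\section*{Introduction}

Let $Y$ be a non-singular irreducible projective surface over $\mathbb C$. An irreducible curve $B\subset Y$ will be called {\it cuspidal} if each of its singular points is a node or an ordinary cusp. We write $g$ for its geometric genus, and $c$ and $n$ for the numbers of cusps and nodes. A finite morphism $f:S\to Y$ is a {\it generic morphism with discriminant curve} $B$ if

$(i)$ the surface $S$ is non-singular and irreducible;

$(ii)$ $f$ is \'etale over $Y\setminus B$;

$(iii)$ $f^*(B)=2R+C$ with $R$ non-singular and irreducible, and $R+C$ reduced;

$(iv)$ $R\to B$ is the normalization.

\noindent We say that $f$ is {\it unique} if every generic morphism onto $Y$ with the same discriminant curve, of whatever degree, is equivalent to $f$, that is, isomorphic to it over $Y$.

For $Y=\PP^2$, Chisini's Conjecture \cite{Chi} says that $f$ is unique if $\deg f\geq5$. The sextic dual to a smooth cubic carries three non-equivalent generic morphisms of degree $4$ \cite{Cat}. Kulikov \cite[Theorem 1]{Ku1} proved uniqueness for plane curves of degree $2d$ under the condition
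\begin{equation}\label{kul}
\deg f>\frac{4(3d+g-1)}{2(3d+g-1)-c}.
\end{equation}
Nemirovski \cite{Nem} deduced it from (\ref{kul}) for $\deg f\geq 12$, and Kulikov \cite{Ku2} settled the case of linear projections. These two results were recently carried over to $\PP^r$ in \cite{Ku3}. For plane curves with worse singularities, both positive results and counterexamples are given in \cite{MP}. In all these papers the base is a projective space.

We replace (\ref{kul}) by the optimal bound and allow the base to be any surface. Three invariants enter the statement.

The {\it essential degree} $k(f)$ is the degree of $S$ over the largest unramified covering of $Y$ through which $f$ factors. It equals $\deg f$ if $Y$ is simply connected, or if the monodromy group of $f$ is the full symmetric group. Next, put
$$\nu(B)=2g-2-(K_Y,B)-c=B^2-3c-2n .$$
For $Y=\PP^2$ this is the denominator in (\ref{kul}). Finally, the cuspidal curves with $c$ cusps and $n$ nodes form a locally closed subset of the Hilbert scheme of $Y$. Families of such curves are called {\it equisingular}, and $m(B)$ denotes the dimension of this subset at $B$. The curve $B$ is {\it rigid} if $m(B)=0$.

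Our main result is the following.

\begin{thm}\label{main}
Let $f:S\to Y$ be a generic morphism onto an arbitrary non-singular projective surface, with discriminant curve $B$. Suppose that $B$ is not rigid and $\nu(B)>0$. If $k(f)\geq5$, then $f$ is unique.
\end{thm}

The next three theorems are consequences of it.

\begin{thm}\label{two}
If $m(B)\geq2$ and $k(f)\geq5$, then $f$ is unique.
\end{thm}

\begin{thm}\label{aut}
Let $\dim{\rm Aut}\,Y\geq2$, and suppose that $B$ is singular or $B^2>0$. If $k(f)\geq5$, then $f$ is unique.
\end{thm}

Theorem \ref{aut} applies to all toric surfaces, all abelian surfaces, products of a curve with $\PP^1$, and the plane blown up at any number of collinear points. Its case $Y=\PP^2$ is Chisini's Conjecture.

Following \cite{Ku3}, call a finite morphism $f:X\to V$ of non-singular irreducible projective varieties {\it generic outside of codimension three} if its discriminant $B$ is irreducible, the monodromy around $B$ is a transposition, and, off a closed subset of codimension three in $V$, the hypersurface $B$ is locally the product of a polydisc with a smooth curve, a node, or an ordinary cusp. Uniqueness and $k(f)$ are defined as before.

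\begin{thm}\label{high}
Let $f:X\to V$ be generic outside of codimension three, $\dim V\geq 3$, and $k(f)\geq5$. If the orbit of $B$ under ${\rm Aut}^0\,V$ has dimension at least two, then $f$ is unique. This is the case whenever $V$ is homogeneous and $B$ is singular.
\end{thm}

The hypotheses of Theorem \ref{two} are sharp, and the inequality $\nu(B)>0$ in Theorem \ref{main} cannot be weakened.

\begin{thm}\label{ex}
1) Every surface $Y$ contains a curve $B$ with $m(B)\geq2$ which is the discriminant curve of three non-equivalent generic morphisms with $k(f)=\deg f=4$.

2) On some surface there is a curve $B$ with $m(B)=1$, $\nu(B)=0$, $c>0$ and $B^2>0$ which is the discriminant curve of generic morphisms of degrees $5$ and $6$.

3) Let $N_1,N_2\geq7$ be odd and coprime. On some surface there is a rigid curve $B$ with $c>0$ and $B^2>0$ which is the discriminant curve of generic morphisms of degrees $N_1$ and $N_2$.

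In 2) and 3) the monodromy groups are the full symmetric groups.
\end{thm}

One case is not decided here, namely that of rigid curves with $\nu(B)>0$ (see 4.5).

The idea of comparing two generic morphisms by means of their fibre product comes from \cite{Ku1}, where the Hodge Index Theorem is applied to its normalization. We keep the fibre product non-normal. It has normal crossings, so it carries an unramified double covering of the kind known for nodal curves as a Wirtinger covering \cite{Bea}. We show that this covering survives when the two morphisms move independently, and this forces their monodromies to agree modulo $2$. Moving one factor against the other is in the spirit of \cite{FH} and \cite{OS}.

Section 1 contains preliminaries. Theorem \ref{main} is proved in section 2, and Theorems \ref{two} -- \ref{high} in section 3. The examples are constructed in section 4.

\section{Auxiliary results.}

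{\bf 1.1.} Near a point of $R$, a generic morphism is determined by the corresponding branch of $B$ (see \cite[1.2 and 1.3]{Ku1}; the argument is local). If this branch is $y=0$, respectively $y^2=x^3$, in local coordinates on $Y$, then there are coordinates $(x,w)$ on $S$ in which $f$ is given by
\begin{equation}\label{forms}
y=w^2,\qquad\mbox{respectively}\qquad 2y=3xw-w^3 .
\end{equation}
So $df$ has rank one at each point of $R$. Its image is a line subbundle $L$ of the pull-back $\Theta_{Y|R}$ of the tangent bundle of $Y$. This subbundle is the saturation of $\Theta_R$, hence depends only on $B$. Put $Q=\Theta_{Y|R}/L$. The map $\Theta_R\to L$ has simple zeros at the cusps and no other zeros. Therefore
$$\deg Q=-(K_Y,B)-(2-2g+c)=\nu(B).$$

\begin{lem}\label{nc}
Let $f_1,f_2$ be generic morphisms with the same discriminant curve. Then the singular locus of $S_1\times_YS_2$ is the diagonally embedded curve $R$. Near each point of $R$ this surface is isomorphic to $\{uv=0\}\subset\mathbb C^3$.
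\end{lem}

\dvo The fibre product is non-singular at $(x_1,x_2)$ if some $f_i$ is unramified at $x_i$. It is also non-singular if $x_1,x_2$ are ramification points over different branches of a node, since there it is given by $w_1^2=x$, $w_2^2=y$. In the remaining case $x_1$ and $x_2$ are the same point of $R$. By (\ref{forms}), the equation in the coordinates $(x,w_1,w_2)$ is then
$$(w_1-w_2)(w_1+w_2)=0\quad\mbox{or}\quad (w_1-w_2)(w_1^2+w_1w_2+w_2^2-3x)=0 .$$
In both cases the two factors have independent differentials. \qed

\noindent{\bf 1.2.} The following two lemmas are classical (see, for instance, \cite{DS}).

\begin{lem}\label{triv}
Let $\mathcal B\subset Y\times M$ be an equisingular family over a complex manifold $M$. Then near each point the pair $(Y\times M,\mathcal B)$ is analytically a product over $M$. Consequently, this pair is a topologically locally trivial fibration over $M$.
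\end{lem}

\dvo The cusps of a nearby fibre lie near the cusps of a given fibre, at most one near each. As $c$ is constant, every cusp persists. In the versal deformation $y^2=x^3+\alpha x+\beta$ only the central fibre has a cusp, so the family is trivial near the cusps. The same reasoning now applies to the nodes. The last assertion follows by gluing local vector fields with a partition of unity. \qed

\begin{lem}\label{dim}
If $m(B)\geq1$, then $m(B)\leq\nu(B)+1$.
\end{lem}

\dvo The number $\nu$ is constant in equisingular families. So we may assume that $B$ is a non-singular point of an equisingular subvariety $M$ of the Hilbert scheme, of the given dimension. The tangent space to $M$ embeds in $H^0(B,\mathcal O_B(B))$. By Lemma \ref{triv}, each of its elements is locally of the form $\theta(F)$, where $F$ is an equation of $B$ and $\theta$ is a vector field. On $R$ the map $\theta\mapsto\theta(F)$ has kernel $L$, so it identifies $Q$ with a subsheaf of the pull-back of $\mathcal O_B(B)$. Hence $\dim M\leq h^0(R,Q)\leq\deg Q+1$. \qed

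\noindent{\bf 1.3.} Put $\pi=\pi_1(Y\setminus B)$. A path from the base point to a non-singular point of $B$ defines a {\it geometric generator}: the loop which follows the path, makes a small positive circuit around $B$, and returns. Since $B$ is irreducible, the geometric generators form a conjugacy class in $\pi$.

A generic morphism $f$ is determined up to equivalence by the action of $\pi$ on the fibre $\Omega_f$ over the base point. A geometric generator $a$ acts as the transposition of a pair $A_f(a)\subset\Omega_f$. The orbits of the normal subgroup generated by these transpositions will be called {\it blocks}. Each block has $k(f)$ elements. Our set of transpositions is closed under conjugation, so every pair contained in a block is of the form $A_f(a)$. For geometric generators $a,b$ put
$$\langle a,b\rangle_f=\#\bigl(A_f(a)\cap A_f(b)\bigr)\bmod 2 .$$

The next statement is a form of Whitney's theorem on line graphs \cite{Whi}.

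\begin{pred}\label{graph}
Let $f_1,f_2$ have the same discriminant curve, and let $\langle\ ,\ \rangle_{f_1}=\langle\ ,\ \rangle_{f_2}$. If $k(f_1)\geq5$, then $f_1$ and $f_2$ are equivalent.
\end{pred}

\dvo The pairing defines a graph $\Gamma_f$ with an action of $\pi$. Its vertices are the geometric generators, where $a$ and $a'$ are identified if $\langle a,\cdot\rangle_f=\langle a',\cdot\rangle_f$. Two vertices are joined if their pairing is $1$. If $k(f)\leq4$, then each connected component of $\Gamma_f$ has at most six vertices.

Let $k(f)\geq5$ and $A_f(a)\neq A_f(a')$. Choose $j\in A_f(a)\setminus A_f(a')$, and choose $l$ in the block of $j$ outside both pairs. Then $\{j,l\}$ meets $A_f(a)$ in one element and misses $A_f(a')$. So the vertices of $\Gamma_f$ are exactly the pairs contained in blocks, and each component has at least ten vertices. Four or more distinct pairs which meet one another have a common element. Hence the maximal complete subgraphs with at least four vertices are the sets of all pairs through a given element of $\Omega_f$. This recovers the $\pi$-set $\Omega_f$ from $\Gamma_f$.

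Now $\Gamma_{f_1}=\Gamma_{f_2}$. Therefore $k(f_2)\geq5$, and $\Omega_{f_1}\simeq\Omega_{f_2}$ as $\pi$-sets. \qed

\section{Proof of Theorem 1.}

By Proposition \ref{graph}, it suffices to prove the following statement, in which the degrees are arbitrary.

\begin{pred}\label{pair}
Let $f_1,f_2$ be generic morphisms with the same discriminant curve $B$. If $m(B)\geq1$ and $\nu(B)>0$, then $\langle\ ,\ \rangle_{f_1}=\langle\ ,\ \rangle_{f_2}$.
\end{pred}

\noindent{\bf 2.1.} Include $B$ in a non-constant equisingular family over a non-singular connected affine curve $T_0$. Let $T$ be the universal covering of $T_0$; it is contractible. Denote by $\mathcal B\subset Y\times T$ the induced family and by $B_t$ its fibres.

By Lemma \ref{triv}, $\pi_1((Y\times T)\setminus\mathcal B)=\pi$. So $f_i$ extends to a finite covering $\mathcal S_i\to Y\times T$ branched along $\mathcal B$. Near a ramification point it is the product of one of the maps (\ref{forms}) with a disc. Its fibres $S_{i,t}\to Y$ are generic morphisms with discriminant curves $B_t$. Put
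$$\mathcal X=\mathcal S_1\times_Y\mathcal S_2,\qquad \mathcal W=\mathcal S_1\times_{Y\times T}\mathcal S_2\subset\mathcal X .$$
The projection $p:\mathcal X\to T\times T$ is proper, its fibre over $(t_1,t_2)$ is $S_{1,t_1}\times_YS_{2,t_2}$, and $\mathcal W$ is the preimage of the diagonal.

\begin{pred}\label{ext}
The restriction map $H^1(\mathcal X,\FF)\to H^1(\mathcal W,\FF)$ is an isomorphism.
\end{pred}

\dvo All cohomology is taken with coefficients in $\FF$. It is enough to show that $R^0p_*\FF$ and $R^1p_*\FF$ are locally constant. Indeed, $T\times T$ and its diagonal are contractible, so the Leray spectral sequence then identifies both groups with $H^1$ of a fibre over the diagonal.

The two sheaves are constructible. By the curve selection lemma, it suffices to check that their pull-backs to each small holomorphic disc $\Delta\to T\times T$ are constant. Let $z$ be a coordinate on $\Delta$, and let $\mathcal X_\Delta\to\Delta$ be the induced family, with fibres $X_z$. The differential of a generic morphism has rank at least one, so one of the two equations of the fibre product can be solved. Thus $\mathcal X_\Delta$ is locally a family of hypersurfaces in $\mathbb C^3$.

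For $x\in X_0$ let $M_x$ be the intersection of a small neighborhood of $x$ with $X_z$, where $z\neq0$ is much smaller still. We use the exact sequence of vanishing cycles \cite[4.2]{Dim}
$$\cdots\to\mathbb H^{j-1}(X_0,\Phi)\to H^j(X_0)\to H^j(X_z)\to\mathbb H^j(X_0,\Phi)\to\cdots$$
The stalk at $x$ of the cohomology sheaf $\mathcal H^j(\Phi)$ is the reduced group $\widetilde H^j(M_x)$. So it remains to prove that
\begin{equation}\label{van}
\mathcal H^0(\Phi)=0\qquad\mbox{and}\qquad H^0(X_0,\mathcal H^1(\Phi))=0 .
\end{equation}
At non-singular points of $X_0$ the set $M_x$ is contractible. Let $(t_1,t_2)$ be the image of $0\in\Delta$.

\smallskip
{\it Case I: $B_{t_1}\neq B_{t_2}$.} The singular points of $X_0$ lie over the finite set $B_{t_1}\cap B_{t_2}$. The Milnor fibre of an isolated singularity of a surface in $\mathbb C^3$ is connected and simply connected \cite{Mil}. If $M_x$ is singular, then up to homotopy it is obtained from this Milnor fibre by attaching cones over the Milnor fibres of its own singular points. So every $M_x$ is connected and simply connected, and (\ref{van}) holds.

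\smallskip
{\it Case II: $B_{t_1}=B_{t_2}$.} We use the notation $R$, $Q$ for this curve; then $\deg Q=\nu(B)>0$. By Lemma \ref{nc} and the Morse lemma with parameters, near a point of $R$ the family has the form
$$uv=\psi(w,z),\qquad\psi(w,0)=0,$$
where $w$ restricts to a coordinate on $R$. Consider the sheaf
$$\mathcal T=\mathcal Ext^1(\Omega^1_{\mathcal X_\Delta/\Delta},\mathcal O_{\mathcal X_\Delta}).$$
In our chart it is $\mathcal O/(u,v,\psi,\partial\psi/\partial w)$. Globally, it is the cokernel of the map $df_1-df_2$ from the sum of the relative tangent bundles of the two factors to $\Theta_Y$, all pulled back to $\mathcal X_\Delta$. The first description shows that $\mathcal T/z\mathcal T$ is a line bundle on $R$, and the second one shows that this bundle is $Q$.

Let $r\leq\infty$ be the order of $\psi$ in $z$. It is the least exponent for which $z^r$ annihilates $\mathcal T$ at a general point of $R$ in the chart. As $R$ is connected, $r$ is the same in all charts. If $r=\infty$, then the family is locally trivial and $\Phi=0$. Otherwise write
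$$\psi=z^r\bigl(s(w)+O(z)\bigr),\qquad s\not\equiv0 .$$
Both $\psi$ and $\partial\psi/\partial w$ are divisible by $z^r$. Therefore multiplication by $z^{r-1}$ identifies $Q$ with $z^{r-1}\mathcal T/z^r\mathcal T$. The Kodaira--Spencer class of the family is a global section of $\mathcal T$, represented in the chart by $\partial\psi/\partial z$. It lies in $z^{r-1}\mathcal T$, and its image in $Q$ is $rs(w)$. So the functions $s$ represent a non-zero global section of $Q$. Since $\deg Q>0$, {\it this section has a zero.}

For $x\in R$, the set $M_x$ retracts by deformation onto its part $|u|=|v|$. This part is the product of a disc in the $w$-plane with a circle, in which the circles over the zeros of $\psi(\cdot,z)$ are collapsed to points. Hence $M_x$ is connected. If $s(x)=0$, then by Rouch\'e's theorem there is such a zero, and $M_x$ is simply connected. If $s(x)\neq0$, then a change of coordinates brings the equation to the form $uv=z^r$.

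Thus $\mathcal H^1(\Phi)$ is supported on $R$, is locally constant on the connected curve $R\setminus\{s=0\}$, and has zero stalks at the zeros of $s$. A global section of it vanishes near a zero of $s$, and therefore everywhere. This proves (\ref{van}). \qed

\noindent{\bf 2.2.} By Lemmas \ref{nc} and \ref{triv}, the singular locus $\mathcal R$ of $\mathcal W$ is a manifold, along which $\mathcal W$ has two transversal smooth branches. Let $\mathcal W'$ be the normalization of $\mathcal W$. The preimage of $\mathcal R$ in $\mathcal W'$ carries a free involution $\iota$ exchanging the branches. In $\mathcal W'\times\FF$ identify $(x,\varepsilon)$ with $(\iota x,\varepsilon+1)$ for all $x$ in this preimage. The result is an unramified double covering of $\mathcal W$. Let $\xi\in H^1(\mathcal W,\FF)$ be its class.

If a loop meets $\mathcal R$ finitely many times, then the value of $\xi$ on it is the number, modulo $2$, of its passages from one local branch to the other. By Proposition \ref{ext}, $\xi$ extends to $\mathcal X$. We obtain

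\begin{lem}\label{even}
Let a loop in $\mathcal W$ meet $\mathcal R$ finitely many times. If it is contractible in $\mathcal X$, then it changes the branch an even number of times.
\end{lem}

\noindent{\bf 2.3.} Since our family of curves is not constant, its total space over $T_0$ is generically finite over $Y$. Let $\overline T_0$ be the smooth completion of $T_0$. There is a non-empty Zariski open set $Y^\circ\subset Y$ over which the closure of the total space in $Y\times\overline T_0$ is \'etale and is contained in $Y\times T_0$. Over $Y^\circ$ the pair $(Y\times T,\mathcal B)$ is then a locally trivial fibration. Take the base point $y$ in $Y^\circ\setminus B$.

\begin{lem}\label{vert}
Every geometric generator in $\pi=\pi_1((Y\times T)\setminus\mathcal B)$ is defined by a path contained in $\{y\}\times T$.
\end{lem}

\dvo After a small perturbation, the path defining the generator lies in $Y^\circ\times T$. Trivialize the fibration along the projection of this path to $Y^\circ$, and push the path into the fibre over $y$. During this homotopy the end point stays in the non-singular part of $\mathcal B$, and the rest of the path avoids $\mathcal B$. So the generator does not change. \qed

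\noindent{\bf 2.4.} {\it Proof of Proposition} \ref{pair}. Let $a,b$ be geometric generators. Joining the paths given by Lemma \ref{vert}, we get a path $\gamma:[0,1]\to\{y\}\times T$ through the base point. It meets $\mathcal B$ only at $\gamma(0)$, the end of the path defining $a$, and at $\gamma(1)$, the end of the path defining $b$. For $j\in\Omega_{f_i}$ let $\gamma_i^j$ be the lift of $\gamma$ to $\mathcal S_i$ passing through $j$. The point $\gamma_i^j(0)$ is a ramification point if and only if $j\in A_{f_i}(a)$. Likewise $\gamma_i^j(1)$ is a ramification point if and only if $j\in A_{f_i}(b)$.

Write $A_{f_1}(a)=\{j,j'\}$ and $A_{f_2}(b)=\{l,l'\}$. Then $\gamma_1^j(0)=\gamma_1^{j'}(0)$ and $\gamma_2^l(1)=\gamma_2^{l'}(1)$. So we have continuous paths $\lambda_i:[-1,1]\to\mathcal S_i$ given by
$$
\lambda_1(\sigma)=\begin{cases}\gamma_1^j(|\sigma|),&\sigma\geq0,\\ \gamma_1^{j'}(|\sigma|),&\sigma\leq0,\end{cases}
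\qquad
\lambda_2(\tau)=\begin{cases}\gamma_2^l(1-|\tau|),&\tau\geq0,\\ \gamma_2^{l'}(1-|\tau|),&\tau\leq0.\end{cases}
$$
Both lie over the single point $y\in Y$. Hence $\lambda_1\times\lambda_2$ maps the whole square $[-1,1]^2$ to $\mathcal X$. Its restriction to the quadrangle $|\sigma|+|\tau|=1$ is a loop in $\mathcal W$, and this loop is contractible in $\mathcal X$. It can meet $\mathcal R$ only at the four vertices.

The vertex $(0,1)$ is mapped to $\mathcal R$ if and only if $l\in A_{f_2}(a)$. In that case $\mathcal W$ has the local equation $w_1^2=w_2^2$ there. The points $(\pm\varepsilon,1-\varepsilon)$ have the same $w_2$ and opposite $w_1$, so the loop changes the branch. In the same way, it changes the branch at $(0,-1)$, $(1,0)$, $(-1,0)$ exactly when $l'\in A_{f_2}(a)$, $j\in A_{f_1}(b)$, $j'\in A_{f_1}(b)$, respectively. The total number of changes is
$$\#\bigl(A_{f_2}(a)\cap A_{f_2}(b)\bigr)+\#\bigl(A_{f_1}(a)\cap A_{f_1}(b)\bigr),$$
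and it is even by Lemma \ref{even}. This proves Proposition \ref{pair} and Theorem \ref{main}. \qed

\begin{zam}
If $k(f)=\deg f$ is $3$ or $4$, then $\Gamma_f$ is a triangle. The action of $\pi$ on it is the monodromy of $f$ in the first case, and of the cubic resolvent of $f$ in the second. So, under the hypotheses of Proposition \ref{pair}, this triple covering is still determined by $B$.
\end{zam}

\section{Uniqueness over certain types of varieties.}

{\bf 3.1.} {\it Proof of Theorem} \ref{two}. By Lemma \ref{dim}, $\nu(B)\geq m(B)-1>0$, so Theorem \ref{main} applies. \qed

\noindent{\bf 3.2.} {\it Proof of Theorem} \ref{aut}. Suppose first that $B$ is non-singular and $B^2>0$. The Galois closure of $f$ is then non-singular. The preimage of $B$ in it is a disjoint union of curves of positive self-intersection, so by the Hodge Index Theorem it is irreducible. Hence all geometric generators act by the same transposition, and $k(f)=2$. Thus $B$ must be singular.

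If the stabilizer of $B$ in ${\rm Aut}^0\,Y$ is finite, then $m(B)\geq2$ and we apply Theorem \ref{two}. Suppose that it is infinite. Its identity component fixes the singular points of $B$. So it acts faithfully on a space of jets at such a point, and is a linear group. Hence it contains $\mathbb G_m$ or $\mathbb G_a$. We show that both cases are impossible.

Let $B$ be invariant under $\mathbb G_m$. Pointwise fixed curves are non-singular, so $B$ is the closure of an orbit. The two limit points of this orbit are distinct, as one sees from an equivariant projective embedding of $Y$. A singular point $o$ of $B$ is one of them, and is therefore a cusp. In coordinates linearizing the action at $o$, an orbit closure through $o$ can be singular only if both weights are non-zero and have the same sign. By \cite{BB}, the points attracted to $o$ then form a Zariski open set $U\simeq\mathbb C^2$ with linear action. The group $\pi_1(U\setminus B)$ is the local fundamental group of the cusp, and it maps onto $\pi$. By (\ref{forms}) and transitivity, $\deg f=3$, a contradiction.

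Let $B$ be invariant under $\mathbb G_a$. Then $Y$ is covered by rational curves, and the action descends to a minimal model, which is $\PP^2$ or a $\PP^1$-bundle over a curve. On $\PP^2$ an invariant irreducible curve is a line or a conic. On a $\PP^1$-bundle it is a fibre or a section. Indeed, if the action on the base is non-trivial, then a horizontal orbit maps to the base injectively. If it is trivial, then a horizontal invariant curve is pointwise fixed, while a general fibre has only one fixed point. So $B$ is either an exceptional curve or the strict transform of a non-singular curve. In both cases it is non-singular, a contradiction. \qed

\noindent{\bf 3.3.} {\it Proof of Theorem} \ref{high}. Put $G={\rm Aut}^0\,V$. Embed $V$ in a projective space, and let $Y\subset V$ be a surface cut out by general hypersurfaces of large degree. By Bertini's theorem, $f^{-1}(Y)$ is non-singular and irreducible, and $B\cap Y$ is a cuspidal curve. At a node or a cusp the two local transpositions are distinct, since otherwise $f^{-1}(Y)$ would be singular. So $f^{-1}(Y)\to Y$ is a generic morphism. The same holds for a second morphism with discriminant $B$. By the Lefschetz theorem \cite{GM}, $\pi_1(Y\setminus B)\to\pi_1(V\setminus B)$ is surjective. Hence restriction to $Y$ preserves both the essential degree and non-equivalence. By Theorem \ref{two}, it suffices to show that $m(B\cap Y)\geq2$.

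The surface $Y$ is transversal to a Whitney stratification of $B$. Therefore the curves $\alpha(B)\cap Y$ form an equisingular family for $\alpha$ near $1\in G$. The curve $B\cap Y$ passes through as many general points of $B$ as we wish. So we may assume that every form of degree $\deg B$ vanishing on it vanishes on $B$. The variety $\alpha(B)$ has the same degree as $B$, hence is cut out, as a set, by forms of this degree. Consequently, $\alpha(B)\cap Y=B\cap Y$ implies $\alpha(B)=B$. Thus $m(B\cap Y)$ is at least the dimension of the orbit $O$ of $B$.

Now let $V$ be homogeneous. Clearly $\dim O>0$. Suppose that $\dim O=1$. The irreducible variety $\{(v,B')\in V\times O\mid v\in B'\}$ has dimension $\dim V$ and maps equivariantly to $V$. All its orbits are therefore open, so it is a single orbit. Then the stabilizer of $B$ is transitive on $B$, and $B$ is non-singular. \qed

\section{Non-equivalent morphisms with the same discriminant curve.}

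{\bf 4.1.} {\it Proof of Theorem} \ref{ex}, 1). Let $B_0\subset\PP^2$ be dual to a smooth cubic. Let $Z\to\PP^2$ be the smallest Galois covering dominating the three generic morphisms of degree $4$ branched along $B_0$ \cite{Cat}. Its local groups at the cusps are $\mathfrak S_3$, so $Z$ is non-singular. Take a finite morphism $h:Y\to\PP^2$ composed with a general projective transformation. The fibre products of $Y$ with $Z$ and with the normalization of $B_0$ are non-singular by transversality, and connected by \cite{FH}. Hence $B=h^{-1}(B_0)$ is an irreducible cuspidal curve, and the three morphisms pull back to non-equivalent generic morphisms with monodromy group $\mathfrak S_4$. Moving $B_0$ by projective transformations, we get $m(B)\geq8$. \qed

\noindent{\bf 4.2.} The other examples are first constructed over open surfaces. They are then completed by means of Kawamata's covering.

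\begin{lem}\label{kaw}
Let $B_0$ be a cuspidal curve on a non-singular projective surface $Y_0$. Let $D$ be a divisor such that $B_0+D$ has simple normal crossings near $D$. Suppose that two finite coverings of $Y_0\setminus D$, with monodromy groups $\mathfrak S_{N_1}$ and $\mathfrak S_{N_2}$, satisfy $(i)$ -- $(iv)$ with respect to $B_0\setminus D$. Then there is a finite morphism $h:Y\to Y_0$ from a non-singular surface such that $B=h^{-1}(B_0)$ is the discriminant curve of generic morphisms of degrees $N_1$, $N_2$ with full symmetric monodromy groups. The branch curve of $h$ meets $B_0$ transversally at non-singular points.
\end{lem}

\dvo Put $q=N_1!\,N_2!$. Choose a divisor $A$ such that $qA-D_i$ is very ample for each component $D_i$ of $D$, and take two general curves $H_{i1},H_{i2}\in|qA-D_i|$. Let $h:Y\to Y_0$ be the abelian covering obtained by extracting the $q$th roots of all the divisors $D_i+H_{ij}$. The surface $Y$ is non-singular \cite[Theorem 1-1-1]{KMM}, the ramification index over each $D_i$ is $q$, and the inertia groups of the curves $H_{ij}$ generate the Galois group.

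By transversality, $B$ is non-singular over the branch curve of $h$, and elsewhere it is locally isomorphic to $B_0$. Every $H_{ij}$ meets $B_0$, so its inertia group preserves the components of $B$. Hence $B$ is irreducible.

By the choice of $q$, the pull-backs of the two coverings have trivial monodromy around $h^{-1}(D)$. So they extend to coverings of $Y$ branched only along $B$, and these have the local forms (\ref{forms}). Since $h$ is Galois and is unramified at a general point of $B_0$, all geometric generators of $B_0$ lift to $Y$. Therefore the monodromy groups still contain all transpositions. \qed

Note that $B^2$, $c$, $n$, and hence $\nu$, are multiplied by $\deg h$ in this construction.

\medskip
\noindent{\bf 4.3.} {\it Proof of Theorem} \ref{ex}, 2). In the $(e,y)$-plane consider the curve
$$e=s^2,\qquad y=(1+s)^3(2-3s)^2 .$$
Its equation is $(y-4+15e-15e^2)^2=e^3(9e-5)^2$. So it has one cusp and one node, and both lie in $U=\{y\neq0,\ e\neq1,\ e\neq4/9\}$. The equations $y=P_5(x)$ and $y=P_6(x)$, where
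$$P_5=\frac{x\,\bigl(3x^2-10x+15(1-e)\bigr)^2}{16},\qquad P_6=-\frac{\bigl(x^2-10x-5(4-9e)\bigr)^3}{18^3\,x},$$
define finite coverings of $U$ of degrees $5$ and $6$ by open subsets of the $(e,x)$-plane. Differentiating in $x$, we find that they are simply ramified along the non-singular curves $(x-1)^2=e$ and $(x-2)^2=9e$. For $e=s^2$ we have
$$P_5(1+s)=P_6(2-3s)=(1+s)^3(2-3s)^2 .$$
So both coverings satisfy $(i)$ -- $(iv)$ with respect to our curve. Their monodromy groups are transitive, and contain a transposition and a $5$-cycle (at $y=\infty$). Hence they are $\mathfrak S_5$ and $\mathfrak S_6$.

Embed $U$ in $\PP^1\times\PP^1$. The curve meets the boundary transversally at $s=1$ and $s=-2/3$. At $s=-1$, $2/3$, $\infty$ it passes through double points of the boundary, where the local equations of the two boundary components have orders $(1,3)$, $(1,2)$, $(2,5)$ on it. These pairs are coprime. So we reach a triple $(Y_0,B_0,D)$ as in Lemma \ref{kaw} by blowing up double points of the boundary only. The action $y\mapsto\lambda y$ of $\mathbb G_m$ lifts to $Y_0$ and moves $B_0$. For $\lambda$ near $1$ the curves $h^{-1}(\lambda B_0)$ form an equisingular family, hence $m(B)\geq1$.

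Theorem \ref{main} now gives $\nu(B)\leq0$. By Lemma \ref{dim}, $\nu(B)=0$ and $m(B)=1$. Finally, $B^2=3c+2n>0$. \qed

\noindent{\bf 4.4.} {\it Proof of Theorem} \ref{ex}, 3). For odd $N\geq7$ put
$$P_N(e,x)=\tfrac12\,x^{N-2}\bigl((N-1)(N-2)x^2-2N(N-2)x+N(N-1)(1-e)\bigr).$$
The derivative in $x$ is a constant multiple of $x^{N-3}((x-1)^2-e)$. For $e=s^2$ the critical values are $0$ and $\chi(\pm s)$, where
$$\chi(s)=(1+s)^{N-1}(1-(N-1)s),\qquad\chi'(s)=-N(N-1)s(1+s)^{N-2}.$$
Let $\chi_+$ and $\chi_-$ be the even and the odd part of $\chi$. They have no common zero, and $\deg\chi_-=N$. The formula for $\chi'$ shows that $\chi_-$ has a triple zero at $s=0$. Its other zeros are simple. Indeed, at a multiple zero $s\neq0$ we would have $(1+s)^{N-2}=(1-s)^{N-2}$, and then $\chi(s)=\chi(-s)$ gives $s=0$. Hence $\mu_N=(\chi_-/\chi_+)^2$ is a rational function of $e$ of degree $N$, with one triple zero, $(N-3)/2$ double zeros, and a pole at infinity.

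Let $E$ be the non-singular projective model of the curve $\mu_{N_1}(e_1)=\mu_{N_2}(e_2)$. It is irreducible because $N_1$ and $N_2$ are coprime. The common value $\mu$ is a function of degree $W=N_1N_2$ on $E$. It has three triple zeros and $(N_1-3)(N_2-3)/2$ double zeros, at which both $e_i$ are local coordinates. Its remaining zeros have order $6$, and there are $b=(N_1+N_2-6)/2$ of them.

Let $B_1\subset E\times\PP^1$ be the curve $y^2=\mu$. It is irreducible, since $\mu$ has a zero of odd order, and $B_1^2=4W$. Let $U$ be the complement of the sections $y=-1$ and $y=\infty$, and of the fibres over the points at which $\mu=1$, $\mu=\infty$, or $\mu$ has a zero of order $6$. In $U$ the curve $B_1$ has cusps over the triple zeros, nodes over the double zeros, and no other singular points. For $N=N_i$ and $e=e_i$, the equation
$$y=P_N(e,x)/\chi_+-1$$
defines a finite covering of $U$ of degree $N$, branched along $y=\pm\chi_-/\chi_+$. It satisfies $(i)$ -- $(iv)$ with respect to $B_1\cap U$.

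The monodromy group is transitive, and contains a transposition and an $(N-2)$-cycle. It is primitive: a proper block of imprimitivity through a fixed point of this cycle consists of fixed points, and $N$ is odd. So the group is $\mathfrak S_N$.

To reach a triple $(Y_0,B_0,D)$ as in Lemma \ref{kaw}, we make the minimal embedded resolution along the boundary. Let $t$ be a local coordinate on $E$. There are three kinds of points.

a) At a zero of $\mu-1$ of order $r$, one branch of $B_1$ is $y+1=t^r$. Its resolution lowers the self-intersection by $r$. The total is $W$.

b) At a pole of order $r$ the curve is $y^{-2}=t^r$, and the self-intersection drops by $2r$. The total is $2W$.

c) At a zero of order $6$ the curve is $y^2=t^6$, and the self-intersection drops by $12$.

\noindent Therefore
$$B_0^2=W-12b=(N_1-6)(N_2-6)>0,$$
$$\nu(B_0)=B_0^2-9-(N_1-3)(N_2-3)=-6b<0 .$$
Lemma \ref{kaw} gives the required curve $B$. It is rigid by Lemma \ref{dim}. \qed

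\noindent{\bf 4.5.} The curves in 4.3 and 4.4 have $\nu(B)\leq0$. We do not know whether the assumption that $B$ moves is needed once $\nu(B)>0$.

\medskip
\noindent{\bf Question.} {\it Does Theorem \ref{main} remain true for rigid curves with $\nu(B)>0$?}

\begin{thebibliography}{99}
\bibitem{Bea} A. Beauville, {\it Prym varieties and the Schottky problem}, Invent. Math. 41 (1977), 149--196.
\bibitem{BB} A. Bia\l ynicki-Birula, {\it Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973), 480--497.
\bibitem{Cat} F. Catanese, {\it On a problem of Chisini}, Duke Math. J. 53 (1986), 33--42.
\bibitem{Chi} O. Chisini, {\it Sulla identit\`a birazionale delle funzioni algebriche di due variabili dotate di una medesima curva di diramazione}, Rend. Ist. Lombardo 77 (1944), 339--356.
\bibitem{DS} T. Dedieu, E. Sernesi, {\it Equigeneric and equisingular families of curves on surfaces}, arXiv:1410.4221.
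\bibitem{Dim} A. Dimca, {\it Sheaves in Topology}, Springer, 2004.
\bibitem{FH} W. Fulton, J. Hansen, {\it A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. 110 (1979), 159--166.
\bibitem{GM} M. Goresky, R. MacPherson, {\it Stratified Morse Theory}, Springer, 1988.
\bibitem{KMM} Y. Kawamata, K. Matsuda, K. Matsuki, {\it Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987), 283--360.
\bibitem{Ku1} Vik.S. Kulikov, {\it On Chisini's conjecture}, Izv. Math. 63:6 (1999), 1139--1170; arXiv:math/9803144.
\bibitem{Ku2} Vik.S. Kulikov, {\it On Chisini's conjecture. II}, Izv. Math. 72:5 (2008), 901--913.
\bibitem{Ku3} Vik.S. Kulikov, {\it On finite covers of projective spaces, generic outside of codimension three}, arXiv:2610.36908.
\bibitem{MP} S. Manfredini, R. Pignatelli, {\it Chisini's conjecture for curves with singularities of type $x^n=y^m$}, Michigan Math. J. 50 (2002), 287--312.
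\bibitem{Mil} J. Milnor, {\it Singular Points of Complex Hypersurfaces}, Ann. of Math. Studies 61, Princeton, 1968.
\bibitem{Nem} S.Yu. Nemirovski, {\it Kulikov's theorem on the Chisini conjecture}, Izv. Math. 65:1 (2001), 71--74.
\bibitem{OS} M. Oka, K. Sakamoto, {\it Product theorem of the fundamental group of a reducible curve}, J. Math. Soc. Japan 30 (1978), 599--602.
\bibitem{Whi} H. Whitney, {\it Congruent graphs and the connectivity of graphs}, Amer. J. Math. 54 (1932), 150--168.
\end{thebibliography}

\end{document}
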